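\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=.9in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\D}{\,\mathrm{d}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Resonances of metric perturbations in even dimensions]{On the existence of resonances and the sharpness of Vodev's bound for metric scattering in even dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The resonances of a Riemannian manifold that is Euclidean outside a compact set are the poles of the continued resolvent of its Laplacian. When the dimension $d$ is even, they lie on the Riemann surface of the logarithm. Vodev bounded their number from above. Tang proved that there are infinitely many for non-flat metrics in dimensions four and six, and Christiansen obtained a sharp lower bound when the perturbation changes the volume. This article treats all even dimensions, assuming only that the manifold is not Euclidean space. We show that every nonphysical sheet contains at least $r^{d-1}$ resonances of modulus at most $r$, up to a logarithmic factor. We also show that all but $O(r^{d-1})$ of the first $e^{cr}$ sheets contain at least $cr^d$ of them, so that every such manifold attains Vodev's bound. The proofs rest on a lower bound for the Hilbert--Schmidt norm of the scattering amplitude, which follows from the boundary rigidity of the Euclidean ball.
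\end{abstract}

\maketitle

\section{Introduction and statements of main results}

This article answers two questions about compactly supported perturbations of the Euclidean metric in even dimensions. The first, studied by S\'a Barreto and Tang \cite{SBT} and by Tang \cite{T}, is whether every nontrivial perturbation has infinitely many resonances. The second is whether every nontrivial perturbation attains Vodev's upper bound \cite{V1,V2} for their number. Both answers are affirmative. No assumption is made on the curvature, topology, volume or trapped geodesics.

Let $d\geq2$ be even and let $\Bb$ be the closed unit ball in $\Rb^d$. By a \emph{metric perturbation} of $\Rb^d$ we mean a smooth connected Riemannian manifold $(X,g)$ without boundary, obtained from $\Rb^d$ by replacing $\Bb$ with a compact manifold $K$ with $\partial K=\Sb^{d-1}$, such that $g$ is Euclidean in a neighborhood of $\{|x|\geq1\}$. The choice of radius is only a normalization. We call $X$ \emph{nontrivial} if it is not isometric to $\Rb^d$.

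Let $P=-\Delta_g$. The resolvent $R(\lambda)=(P-\lambda^2)^{-1}$ is holomorphic for $0<\arg\lambda<\pi$. As an operator $L^2_{\mathrm{comp}}\to L^2_{\mathrm{loc}}$, it continues meromorphically to the logarithmic cover $\Lambda$ of $\mathbb C\setminus\{0\}$, see \cite{SZ}. Its poles are the \emph{resonances}, and they are counted with multiplicity. We write
\[
\Lambda_m=\{m\pi<\arg\lambda<(m+1)\pi\},\qquad m\in\mathbb Z,
\]
and denote by $n_m(r)$ the number of resonances in $\Lambda_m$ with $|\lambda|\leq r$. Self-adjointness gives $n_{-m}=n_m$. The number of resonances with $|\lambda|\leq r$ and $|\arg\lambda|\leq a$ is denoted by $N(r,a)$. Euclidean space has no resonances on $\Lambda$, and in general one has the following estimate.

\begin{theorem}[\cite{V1,V2}]\label{Vodev}
There is a constant $C$ such that $N(r,a)\leq Ca\left(r^d+(\log a)^d\right)$ for $r,a>1$.
\end{theorem}

Lower bounds have required further hypotheses. S\'a Barreto and Tang \cite{SBT} used heat invariants to produce infinitely many resonances for non-flat metrics on $\Rb^3$. Tang \cite{T} did so on $\Rb^4$ and $\Rb^6$, and in higher even dimensions under additional conditions on the metric. The work closest to ours is that of Christiansen \cite{C17}, who proved $n_{\pm1}(r)\geq cr^d$ for obstacles and for metric perturbations with $\vol K\neq\vol\Bb$. Christiansen and Hislop showed that each $n_m$ with $m\ne0$ has order of growth $d$ for generic potentials \cite{CH10} and for obstacles \cite{CH17}. To our knowledge, the following has remained open, including its first part.

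\begin{question}\label{Q}
Let $d$ be even. Does every nontrivial metric perturbation of $\Rb^d$ have infinitely many resonances? Does it attain the bound of Theorem \ref{Vodev}?
\end{question}

Our main results are as follows.

\begin{theorem}\label{EachSheet}
Let $X$ be a nontrivial metric perturbation of $\Rb^d$, with $d$ even. There is $c>0$ such that, for every $m\neq0$,
\[
\limsup_{r\to\infty}\frac{n_m(r)}{r^{d-1}}\geq c\log(1+2|m|)
\qquad\text{and}\qquad
\liminf_{r\to\infty}\frac{(\log r)^{3(d-1)}\,n_m(r)}{r^{d-1}}>0 .
\]
In particular, a metric perturbation that has only finitely many resonances on one nonphysical sheet is isometric to $\Rb^d$.
\end{theorem}

\begin{theorem}\label{MostSheets}
Let $X$ be a nontrivial metric perturbation of $\Rb^d$, with $d$ even. There are $c,C>0$ such that, for every $r\geq C$, the inequality
\[
n_m(r)\geq cr^d
\]
holds for all $0<|m|\leq e^{cr}$ with at most $Cr^{d-1}$ exceptions. If $\vol K\neq\vol\Bb$, there are no exceptions.
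\end{theorem}

Summing over the sheets and using Theorem \ref{Vodev}, we obtain, with new constants,
\[
c\,ar^d\leq N(r,a)\leq C\,ar^d\qquad\text{for } r\geq C,\quad Cr^{d-1}\leq a\leq e^{cr}.
\]
Thus both parts of Question \ref{Q} are settled. When $\vol K=\vol\Bb$, the exceptional sheets may depend on $r$, and we do not prove the optimal bound $cr^d$ on a fixed sheet. Our arguments do not apply in odd dimensions.

The geometry enters both theorems through one estimate on the scattering matrix $S(\lambda)$. This operator acts on $L^2(\Sb^{d-1})$ and is normalized to equal $I$ for $\Rb^d$.

\begin{theorem}\label{HSbound}
If $X$ is nontrivial, then there is $c>0$ such that, for all large $r$,
\[
\int_r^{2r}\|S(\lambda)-I\|_{\HS}^2\D\lambda\geq cr^d .
\]
\end{theorem}

The proofs are given in the next section. Following Christiansen and Hislop, we identify the resonances on $\Lambda_m$ with the zeros of $\det(I+m(S-I))$. Theorem \ref{HSbound} shows that this determinant is large on one boundary ray of $\Lambda_0$, where its argument is controlled. A smoothed version of Carleman's formula \cite{L} then gives Theorem \ref{EachSheet}. For Theorem \ref{MostSheets}, we first treat unequal volumes, using the Weyl law for the scattering phase as in \cite{C17}. The general case follows by polynomial interpolation in the sheet number $m$.

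We end this section by recording the known results that are used below. Let $P_0=-\Delta$ on $\Rb^d$. Let $J:L^2(\Rb^d)\to L^2(X)$ be multiplication by a smooth function that vanishes near $\Bb$ and equals $1$ for $|x|\geq2$. The wave operators $W_\pm=\lim_{t\to\pm\infty}e^{itP}Je^{-itP_0}$ exist as strong limits, and they are isometries intertwining $P_0$ and $P$. The unitary operator $\mathbf S=W_+^*W_-$ satisfies
\begin{equation}\label{fibres}
\Gamma_\lambda\mathbf S=S(\lambda)\Gamma_\lambda,\qquad
\Gamma_\lambda f(\omega)=(2\pi)^{-d/2}\lambda^{(d-1)/2}\widehat f(\lambda\omega),\quad\lambda>0 .
\end{equation}
We put $A(\lambda)=S(\lambda)-I$ and $(\iota f)(\omega)=f(-\omega)$. The closure of $\Lambda_0$ in $\Lambda$ is written $\overline\Lambda_0$.

\begin{theorem}\label{Known}
The operator $A(\lambda)$ extends to a meromorphic family of trace class operators on $\Lambda$. Both $A$ and $R$ are holomorphic near $\overline\Lambda_0$, and the following hold.
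\begin{enumerate}
\item \cite{CH16} $S(\lambda)$ is unitary for $\arg\lambda=0$, and $S(e^{i\pi}\lambda)=2I-\iota S(\lambda)^{-1}\iota$.
\item \cite{CH16,CH17} For an integer $m\geq1$ and $\lambda_0\in\Lambda_0$, the multiplicity of $e^{im\pi}\lambda_0$ as a resonance is the order of vanishing of $\det(I+mA(\lambda))$ at $\lambda_0$.
\item \cite{PZ} There are first order differential operators $L_1,L_2$, with smooth coefficients compactly supported in $\{|x|>1\}$, such that
\[
A(\lambda)f(\omega)=\lambda^{d-2}\int e^{-i\lambda x\cdot\omega}\,\bigl(L_1R(\lambda)L_2E_\lambda f\bigr)(x)\D x,
\qquad E_\lambda f(x)=\int_{\Sb^{d-1}}e^{i\lambda x\cdot\omega'}f(\omega')\D\omega' .
\]
\item \cite{B,CV} For $\chi\in C_c^\infty(X)$, one has $\|\chi R(\lambda)\chi\|\leq e^{C|\lambda|}$ for $\lambda\in\overline\Lambda_0$, $|\lambda|\geq1$.
\item \cite{C98} A continuous branch of $\arg\det S(\lambda)$, $\lambda>0$, equals $\gamma\lambda^d+O(\lambda^{d-1})$ as $\lambda\to\infty$. Here $\gamma$ is $\vol K-\vol\Bb$ times a nonzero dimensional constant.
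\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{G}; see also \cite{BI}]\label{Rigid}
Let $K$ be a compact connected Riemannian manifold with boundary $\Sb^{d-1}$. If the distance in $K$ between any two boundary points $x,y$ is $|x-y|$, then there is an isometry $K\to\Bb$ fixing the boundary.
\end{theorem}

The last tool is Green's formula for the logarithm of a holomorphic function. We write $\zeta=\tau+i\theta$ and $\Sigma=\{0\leq\theta\leq\pi\}$.

\begin{lemma}\label{Green}
Let $F$ be holomorphic near $\Sigma$, with zeros $\zeta_j$ in $\Sigma$ and none on $\partial\Sigma$. Let $u=\log|F|$, and let $\phi$ be a continuous argument of $F$ on each boundary line. Then, for $\psi\in C_c^2(\Sigma)$,
\begin{equation}\label{GreenEq}
2\pi\sum_j\psi(\zeta_j)=\iint_\Sigma u\,\Delta\psi\D\tau\D\theta+\int_{\Rb}\bigl[\phi\,\psi_\tau-u\,\psi_\theta\bigr]_{\theta=0}^{\theta=\pi}\D\tau .
\end{equation}
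\end{lemma}

Indeed, $\Delta u=2\pi\sum_j\delta_{\zeta_j}$, and the relation $u_\theta=-\phi_\tau$ allows one integration by parts along $\partial\Sigma$.

\section{Proofs}

From now on $q=d-1$, which is an odd integer. The letters $c,C$ stand for positive constants that may vary between occurrences. They do not depend on $r$, $m$ or $z$ unless a subscript indicates otherwise.

We start with Theorem \ref{HSbound}. Let $\Phi_t$ and $\Phi^0_t$ be the geodesic flows on $T^*X$ and $T^*\Rb^d$. A point $(y,\xi)$ with $\xi\ne0$ is called \emph{incoming} if $|y+t\xi|>2$ for all $t\leq0$, and \emph{outgoing} if this holds for all $t\geq0$. Both conditions are open.

\begin{lemma}\label{Deflect}
If $X$ is nontrivial, there are an incoming point $\rho$ and $T>0$ such that $\Phi_T\rho$ is outgoing and $\Phi_T\rho\neq\Phi^0_T\rho$.
\end{lemma}

\begin{proof}
Assume the contrary. A geodesic that leaves $K$ never returns to it and eventually becomes outgoing. The flow preserves the Liouville measure and $K$ has finite volume, so almost every geodesic that enters $K$ also leaves it. Hence almost every incoming $\rho$ satisfies $\Phi_T\rho=\Phi^0_T\rho$ for all $T>0$ such that $\Phi^0_T\rho$ is outgoing. By continuity, every incoming $\rho$ has this property.

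Consider a complete unit speed geodesic that meets $X\setminus K$. After reversing its direction if necessary, it passes through an incoming point. Therefore it coincides with a unit speed straight line at all times when that line is outside $\Bb$, and it lies in $K$ at all other times. Applying this to minimizing geodesics gives
\[
\operatorname{dist}_X(x,y)=|x-y|\qquad\text{for }|x|,|y|>1,
\]
and by continuity for $x,y\in\partial K$. A minimizing geodesic between two points of $\partial K$ stays in $K$. By Theorem \ref{Rigid}, $X$ is isometric to $\Rb^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{HSbound}]
Put $h=1/r$. Let $B=b(-ih\nabla)a(x)$ with $a,b\in C_c^\infty(\Rb^d)$. We claim that
\begin{equation}\label{Cook}
\|(W_\pm-J)B\|\to0\qquad\text{as }h\to0,
\end{equation}
provided that $\operatorname{supp}a\times\operatorname{supp}b$ consists of outgoing points for the sign $+$, and of incoming points for the sign $-$. By Cook's formula,
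\[
(W_\pm-J)B=\frac{ih}{2}\int_0^{\pm\infty}e^{ithP/2}(PJ-JP_0)e^{-ithP_0/2}B\D t .
\]
Here $PJ-JP_0$ is a first order operator supported in $1\leq|x|\leq2$, and the kernel of $e^{-ithP_0/2}B$ is
\[
(2\pi h)^{-d}a(y)\int e^{i((x-y)\cdot\xi-t|\xi|^2/2)/h}\,b(\xi)\D\xi .
\]
On the relevant supports, $|x-y-t\xi|\geq c(1+|t|)$. Integration by parts in $\xi$ shows that the integrand in Cook's formula has norm $O(h^M(1+|t|)^{-M})$ for every $M$. This proves \eqref{Cook}.

The conclusion of Lemma \ref{Deflect} is an open condition, and it is preserved when $\xi$ is rescaled and $T$ is rescaled inversely. Thus it holds, with one $T$, for all $\rho$ in a small open set $U$ whose closure lies in $\{1<|\xi|<2\}$. Choose an incoming $B$ whose symbol equals $1$ on $U$, with $\operatorname{supp}b\subset\{1<|\xi|<2\}$. Choose an outgoing $B'$ whose symbol equals $1$ on $\Phi_T(U)$.

For $\rho=(y,\xi)$, let
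\[
\varphi_\rho(x)=(\pi h)^{-d/4}e^{ix\cdot\xi/h-|x-y|^2/2h}.
\]
Fix $\rho\in U$. By Egorov's theorem \cite{Z}, the function $v=e^{-iThP/2}JB\varphi_\rho$ concentrates in phase space at $\Phi_T\rho$ as $h\to0$, and its norm tends to $1$. In particular, $v=JB'J^*v+o(1)$ in $L^2$. Applying \eqref{Cook} twice gives
\[
e^{-iThP/2}W_-B\varphi_\rho=W_+B'J^*v+o(1),
\]
and hence $\mathbf SB\varphi_\rho=e^{iThP_0/2}B'J^*v+o(1)$. The right side concentrates at $\Phi^0_{-T}\Phi_T\rho\neq\rho$, so it is asymptotically orthogonal to $B\varphi_\rho$. Therefore $\|(\mathbf S-I)B\varphi_\rho\|^2\to2$. The functions $\varphi_\rho$ resolve the identity, and Fatou's lemma yields
\[
\liminf_{h\to0}(2\pi h)^d\|(\mathbf S-I)B\|_{\HS}^2
=\liminf_{h\to0}\int_{T^*\Rb^d}\|(\mathbf S-I)B\varphi_\rho\|^2\D\rho\geq2|U| .
\]

On the other hand, $\Gamma_\lambda B=0$ unless $r<\lambda<2r$. Moreover, $\|\Gamma_\lambda B\|\leq C$ by the trace estimate \cite[Theorem 7.1.26]{H} and scaling. By \eqref{fibres},
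\[
\|(\mathbf S-I)B\|_{\HS}^2=\int_0^\infty\|A(\lambda)\Gamma_\lambda B\|_{\HS}^2\D\lambda\leq C\int_r^{2r}\|A(\lambda)\|_{\HS}^2\D\lambda .
\]
The theorem follows from the last two displays.
\end{proof}

We now let the sheet number be a real parameter. For $z\geq1$, define
\[
F_z(\lambda)=\det(I+zA(\lambda))=\sum_{k=0}^\infty e_k(\lambda)z^k,\qquad e_k(\lambda)=\operatorname{tr}{\textstyle\bigwedge^k}A(\lambda).
\]
For a given $z$, we write $u(\zeta)=\log|F_z(e^\zeta)|$. The restrictions of $u$ to $\theta=0$ and $\theta=\pi$ are denoted by $u_0(\tau)$ and $u_\pi(\tau)$, and the corresponding continuous arguments by $\phi_0(\tau)$ and $\phi_\pi(\tau)$. The zeros of $F_z(e^\zeta)$ in $\Sigma$ are $\zeta_j=\tau_j+i\theta_j$. Two lemmas are needed for both main theorems.

\begin{lemma}\label{Estimates}
There are $c_0,C_0>0$ such that, for $\lambda\in\overline\Lambda_0$ with $|\lambda|\geq1$,
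\begin{equation}\label{upper}
|e_k(\lambda)|\leq\exp\bigl(k(C_0|\lambda|-c_0k^{1/q})\bigr),\qquad
\log|F_z(\lambda)|\leq C(|\lambda|+\log z)^d .
\end{equation}
The function $F_z$ has no zeros on $\partial\Lambda_0$. For $\tau\geq0$ and suitable branches of the arguments,
\begin{gather}
0\leq u_0(\tau)\leq u_\pi(\tau)\leq C(e^\tau+\log z)^q\log(1+2z),\label{modulus}\\
|\phi_\pi(\tau)|+|\phi_0(\tau)-\gamma e^{d\tau}|\leq C(e^\tau+\log z)^q.\label{phase}
\end{gather}
If $X$ is nontrivial, then for all $t\geq C$,
\begin{equation}\label{lower}
\int_t^{t+1}u_\pi(\tau)\D\tau\geq c\,e^{qt}\log(1+2z).
\end{equation}
\end{lemma}

\begin{proof}
By parts (3) and (4) of Theorem \ref{Known} and elliptic regularity,
\[
A(\lambda)f(\omega)=\int e^{-i\lambda x\cdot\omega}w(x)\D x,
\]
where $w$ depends linearly on $f$, is supported in a fixed ball, and satisfies $\|w\|\leq e^{C|\lambda|}\|f\|$. Replace the exponential by its Taylor polynomial of degree $L$. This changes $A(\lambda)$ by at most $e^{C|\lambda|-L}$ in norm. The new operator takes values in the polynomials of degree at most $L$ on the sphere, a space of dimension at most $C(1+L)^q$. Hence the singular values obey
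\begin{equation}\label{singular}
s_j(A(\lambda))\leq\exp(C|\lambda|-cj^{1/q}).
\end{equation}
It follows that
\[
|e_k|\leq\sum_{j_1<\dots<j_k}s_{j_1}\cdots s_{j_k}
\leq\exp\Bigl(Ck|\lambda|-\frac c2\sum_{j\leq k}j^{1/q}\Bigr)\Bigl(\sum_{j\geq1}e^{-cj^{1/q}/2}\Bigr)^k .
\]
This gives the first bound in \eqref{upper}. The second follows by summing over $k$.

Now let $\lambda=e^\tau>0$, and let $a_j$ be the eigenvalues of the normal operator $A(\lambda)$. Unitarity of $S(\lambda)$ gives $|a_j|\leq2$ and $2\Re a_j=-|a_j|^2$. By part (1) of Theorem \ref{Known},
\begin{equation}\label{rays}
F_z(e^{i\pi}\lambda)=\prod_j(1-z\bar a_j),\qquad
F_z(\lambda)=\det S(\lambda)\prod_j\bigl(1-(z-1)\bar a_j\bigr).
\end{equation}
For $y\geq0$ we have
\[
\Re(1-y\bar a_j)\geq1,\qquad|1-y\bar a_j|^2=1+y(y+1)|a_j|^2 .
\]
Thus there are no boundary zeros, and $0\leq u_0\leq u_\pi$. Furthermore, the sum of the principal arguments of the factors in each product in \eqref{rays} is continuous in $\lambda$.

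By \eqref{singular}, the numbers $z|a_j|$ have bounded sum once the largest $C(\lambda+\log z)^q$ of them are removed. Each removed factor has modulus at most $1+2z$ and argument less than $\pi/2$ in absolute value. This proves \eqref{modulus} and, together with part (5) of Theorem \ref{Known}, also \eqref{phase}.

Finally, concavity of the logarithm and $|a_j|^2\le 4$ give
\[
u_\pi(\tau)=\frac12\sum_j\log\bigl(1+z(z+1)|a_j|^2\bigr)\geq\frac14\log(1+2z)\,\|A(e^\tau)\|_{\HS}^2 .
\]
Hence \eqref{lower} follows from Theorem \ref{HSbound}.
\end{proof}

Let $\chi(\tau)=\cos^4(\pi\tau/4)$ for $|\tau|\leq2$ and $\chi(\tau)=0$ otherwise, and put
\[
\eta_t(\zeta)=\chi(\tau-t)\sinh2\theta .
\]
Since $\chi''\geq-\frac{\pi^2}{4}\chi$, we have $\Delta\eta_t\geq\eta_t\geq0$ on $\Sigma$. As usual, $u^\pm=\max(\pm u,0)$.

\begin{lemma}\label{Basic}
For $z\geq1$ and $t\geq2$,
\begin{equation}\label{basic}
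2\pi\sum_j\eta_t(\zeta_j)+\int u_\pi(\tau)\chi(\tau-t)\D\tau+\iint_\Sigma u^-\eta_t
\leq\iint_\Sigma u^+\Delta\eta_t+C(e^t+\log z)^q .
\end{equation}
In particular,
\begin{equation}\label{tempered}
\sum_{|\tau_j-t|\leq1}\theta_j+\iint_{\Sigma\cap\{|\tau-t|\leq1\}}|u|\,\theta\D\tau\D\theta\leq C_ze^{dt}.
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{GreenEq} to $\eta_t$. The boundary integrand is
\[
\phi_\pi(\tau)\,\chi'(\tau-t)\sinh2\pi-2\bigl(u_\pi(\tau)\cosh2\pi-u_0(\tau)\bigr)\chi(\tau-t).
\]
Then \eqref{basic} follows from \eqref{phase}, $0\leq u_0\leq u_\pi$ and $\Delta\eta_t\geq\eta_t$. Combining it with \eqref{upper} gives \eqref{tempered}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{EachSheet}]
We may assume $m\geq1$. Take $z=m$ and $\ell=\log(1+2m)$. By part (2) of Theorem \ref{Known}, $n_m(r)$ counts the zeros with $\tau_j\leq\log r$.

We construct a rapidly decreasing harmonic test function. For a positive integer $T$, to be fixed below, set
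\[
G(w)=\exp\bigl(-e^{-T/3}\cosh(w/3)\bigr),\qquad H=qG-G' .
\]
Let $w=s+i\theta\in\Sigma$ and $y=e^{(|s|-T)/3}$. Since $\cos(\theta/3)\geq\frac12$, we have
\[
|G(w)|\leq e^{-y/4},\qquad|G(w)-1|\leq y,\qquad|G'(w)|\leq ye^{-y/4}.
\]
Consequently, with a constant independent of $T$,
\begin{equation}\label{window}
\int_{\Rb}\bigl|H(s+i\theta)-q\mathbf 1_{[-T,T]}(s)\bigr|\D s\leq C,\qquad0\leq\theta\leq\pi .
\end{equation}
Write $r=e^t$ and $s=\tau-t$, and define
\[
\psi(\zeta)=-\Im\bigl(e^{-q(\zeta-t)}G(\zeta-t)\bigr).
\]
This function is harmonic and vanishes for $\theta=0$, so
\begin{equation}\label{decay}
|\psi|+|\psi_\tau|\leq C_T\,\theta\exp(-c_Te^{|s|/3}),\qquad|\psi_\theta|\leq C_T\exp(-c_Te^{|s|/3}).
\end{equation}
For $\theta=0$ we have $\psi_\theta=e^{-qs}H(s)$. Because $q$ is odd, for $\theta=\pi$ we have
\[
\psi_\theta=-e^{-qs}\Re H(s+i\pi),\qquad\psi_\tau=-e^{-qs}\Im H(s+i\pi).
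\]

Let $\tau_*=4+\log\ell$. Apply \eqref{GreenEq} to $\beta(\tau)\psi$, where $\beta=1$ on $[\tau_*,\tau^*]$, $\beta=0$ outside $[\tau_*-1,\tau^*+1]$, and $\|\beta\|_{C^2}\leq C$. By \eqref{modulus}, \eqref{phase}, \eqref{tempered} and \eqref{decay}, the terms supported in $[\tau^*,\tau^*+1]$ tend to zero as $\tau^*\to\infty$. For fixed $m$ and $T$, the terms supported in $[\tau_*-1,\tau_*]$ tend to zero as $r\to\infty$. Thus
\begin{equation}\label{Carleman}
2\pi\sum_{\tau_j\geq\tau_*}\psi(\zeta_j)=\int_{\tau_*}^\infty e^{-qs}\Bigl(u_0H(s)+u_\pi\Re H(s+i\pi)-\phi_\pi\Im H(s+i\pi)\Bigr)\D\tau+o(1).
\end{equation}

For $\tau\geq\tau_*$, each of $u_0$, $u_\pi$ and $|\phi_\pi|$ is at most $C\ell r^qe^{qs}$. By \eqref{window}, replacing $H$ with $q\mathbf 1_{[-T,T]}$ changes the integral by at most $C\ell r^q$. After this replacement the last term vanishes and the first is nonnegative. By \eqref{lower}, the second contributes at least $cT\ell r^q$ for large $r$. The constants $c$ and $C$ here depend on neither $T$ nor $m$. Fix $T$ with $cT\geq C+1$. Then \eqref{decay} and \eqref{Carleman} give, for $r\geq C_m$,
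\begin{equation}\label{weighted}
\sum_{\tau_j\geq\tau_*}\theta_j\exp\bigl(-c_T(e^{\tau_j}/r)^{1/3}\bigr)\geq c\,\ell r^q .
\end{equation}

The left side is at most $\pi c_T\int_0^\infty n_m(ry^3)e^{-c_Ty}\D y$. If $M=\limsup_{r\to\infty} n_m(r)/r^q$ is finite, this is at most $(CM+o(1))r^q$. Hence $M\geq c\ell$, which is the first assertion.

By \eqref{tempered}, the zeros with $e^{\tau_j}>Cr(\log r)^3$ contribute $o(1)$ to \eqref{weighted} when $C$ is large enough. Therefore $n_m(Cr(\log r)^3)\geq c\ell r^q$ for all large $r$, and the second assertion follows.
\end{proof}

We turn to Theorem \ref{MostSheets}. The next lemma shows that the determinant cannot be large on a sheet with few resonances. Let
\[
\Omega=\{\tau<3,\ 0<\theta<\pi\}.
\]

\begin{lemma}\label{FewZeros}
Suppose that $r_\nu\to\infty$ and that the integers $m_\nu\geq1$ satisfy $\log m_\nu=o(r_\nu)$ and $n_{m_\nu}(e^4r_\nu)=o(r_\nu^d)$. Put
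\[
v_\nu(\zeta)=r_\nu^{-d}\log|F_{m_\nu}(r_\nu e^\zeta)| .
\]
Then $v_\nu^+\to0$ locally uniformly on $\Omega$, and $\gamma=0$.
\end{lemma}

\begin{proof}
Extend $v_\nu$ by zero to $\theta>\pi$. Let $\psi$ be a test function supported in a fixed compact subset of $\{\tau<4,\ \theta>0\}$. The hypothesis on the zeros, together with \eqref{GreenEq}, \eqref{modulus} and \eqref{phase}, gives
\[
\Bigl|\iint v_\nu\,\Delta\psi\Bigr|\leq o(1)\|\psi\|_{C^1}.
\]
Fix a small $\varepsilon>0$, and let $w_\nu$ be the convolution of $v_\nu$ with a nonnegative radial mollifier supported in the disc of radius $\varepsilon$. On $\{\tau<4-\varepsilon,\ \theta>\varepsilon\}$ we have $\Delta w_\nu\to0$ locally uniformly. The functions $w_\nu$ are locally uniformly bounded above by \eqref{upper}, and they vanish for $\theta>\pi+\varepsilon$.

Take a compact rectangle $Q$ in this region whose interior meets $\{\theta>\pi+\varepsilon\}$. Subtract from $w_\nu$ the logarithmic potential of $\mathbf 1_Q\Delta w_\nu$, which tends to zero uniformly on $Q$. The resulting functions are harmonic inside $Q$, are bounded above, and tend to zero on an open subset. By Harnack's inequality and the identity theorem, they tend to zero locally uniformly inside $Q$. Thus $w_\nu\to0$ locally uniformly. Subharmonicity gives $v_\nu\leq w_\nu$ for $\varepsilon<\theta<\pi-\varepsilon$. Since $\varepsilon$ is arbitrary, the first assertion follows.

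Now apply the same argument to $F_{m_\nu}(\lambda)e^{-i\gamma\lambda^d}$, extending by zero across $\theta=0$ instead. This is permitted by the bound for $\phi_0$ in \eqref{phase}. It shows that $w_\nu+\gamma\Im e^{d\zeta}\to0$ for $\tau<3$ and $\varepsilon<\theta<\pi-\varepsilon$. Hence $\gamma=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MostSheets}]
It is enough to consider $m\geq1$. Suppose first that $\vol K\neq\vol\Bb$, that is, $\gamma\neq0$. If the assertion without exceptions failed for every choice of $c$ and $C$, there would be sequences as in Lemma \ref{FewZeros}. This would force $\gamma=0$, a contradiction.

Now let $X$ be any nontrivial metric perturbation. By \eqref{upper}, there is a constant $C_1$ such that, with $D(r)=\lceil C_1r^q\rceil$,
\begin{equation}\label{tail}
\sum_{k>D(r)}|e_k(\lambda)|z^k\leq1\qquad\text{for }\lambda\in\overline\Lambda_0,\quad1\leq|\lambda|\leq e^3r,\quad1\leq z\leq e^r,\quad r\geq1 .
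\end{equation}
Suppose that the theorem is false. Then there are $r_\nu\to\infty$ and sets $E_\nu$ of $D(r_\nu)+1$ integers in $[1,e^{r_\nu/\nu}]$ such that
\[
n_m(e^4r_\nu)\leq r_\nu^d/\nu\qquad\text{for all }m\in E_\nu .
\]
We abbreviate $r=r_\nu$ and $D=D(r_\nu)$. Lemma \ref{FewZeros} applies to every selection $m_\nu\in E_\nu$. Therefore
\[
\max_{m\in E_\nu}|F_m(re^\zeta)|\leq e^{o(r^d)}\qquad\text{locally uniformly on }\Omega .
\]

By \eqref{tail}, the polynomial $\sum_{k\leq D}e_k(re^\zeta)z^k$ satisfies the same bound at the $D+1$ points $z\in E_\nu$. These points are distinct integers, so the coefficients of the Lagrange polynomials
\[
\prod_{m'\in E_\nu\setminus\{m\}}\frac{z-m'}{m-m'}
\]
have modulus at most $(1+e^{r/\nu})^D=e^{o(r^d)}$. Interpolation gives
\begin{equation}\label{coefficients}
\max_{k\leq D}|e_k(re^\zeta)|\leq e^{o(r^d)}\qquad\text{locally uniformly on }\Omega .
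\end{equation}

We next improve this estimate for the coefficients of high index. Fix $0<\alpha<C_1$ and $\zeta\in\Omega$. Choose a compact rectangle in $\Omega$ that contains $\zeta$ in its interior and whose left side lies in $\{C_0e^\tau\leq c_0\alpha^{1/q}/2\}$. On that side, \eqref{upper} gives, for large $\nu$,
\[
\log|e_k|\leq-\tfrac12c_0\alpha^{1+1/q}r^d\qquad\text{for }k\geq\alpha r^q .
\]
On the other three sides we have \eqref{coefficients}. The left side has positive harmonic measure at $\zeta$, and $\log|e_k|$ is subharmonic. Hence there is $b(\alpha,\zeta)>0$ such that
\begin{equation}\label{small}
\limsup_{\nu\to\infty}\;r^{-d}\max_{\alpha r^q\leq k\leq D}\log|e_k(re^\zeta)|\leq-b(\alpha,\zeta).
\end{equation}

Finally, we take the parameter $z$ exponentially large. For $0<\delta\leq1$, let
\[
V_\delta(\zeta)=\limsup_{\nu\to\infty}\;r^{-d}\log^+\bigl|F_{e^{\delta r}}(re^\zeta)\bigr|,\qquad\zeta\in\Omega .
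\]
From \eqref{tail}, \eqref{coefficients} and \eqref{small} we obtain
\[
0\leq V_\delta(\zeta)\leq C_1\delta,\qquad V_\delta(\zeta)\leq\max\bigl(\alpha\delta,\ C_1\delta-b(\alpha,\zeta)\bigr).
\]
Since $\alpha$ is arbitrary, the bounded functions $V_\delta/\delta$ tend to zero pointwise as $\delta\to0$.

Apply \eqref{basic} with $z=e^{\delta r}$ and $t=\log r$. By \eqref{lower}, its left side is at least $c\delta r^d$, while its last term is $O(r^q)$. By \eqref{upper}, $r^{-d}u^+$ is uniformly bounded on the support of $\eta_t$. We may therefore divide by $r^d$ and use the reverse Fatou lemma to get
\[
c\leq\iint_\Omega\frac{V_\delta}{\delta}\,\Delta\eta_0\D\tau\D\theta ,
\]
with $c>0$ independent of $\delta$. By dominated convergence, the right side tends to zero as $\delta\to0$. This contradiction proves the theorem.
\end{proof}

\end{document}
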